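\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\Lau}{\mathcal L}
\newcommand{\Ron}{\mathcal R}
\newcommand{\gen}{\mathfrak g}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\wid}{wid}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{Def}{Definition}
\newtheorem{Th}{Theorem}
\newtheorem{Pro}{Proposition}
\newtheorem{Le}{Lemma}
\newtheorem{Cor}{Corollary}

\begin{document}

\title[Irreducible factors of lacunary polynomials]{The number of irreducible factors of a lacunary polynomial in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a complex polynomial with $t$ terms has at most $8t^2/3$ irreducible factors other than monomials and binomials, whatever its degree, its coefficients and its number of variables. For factors of bounded degree whose Newton polytope is not centrally symmetric, and in particular for linear factors with at least three terms, we obtain the bound $O(t\log^2t)$. This is optimal up to the logarithmic factor.
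\end{abstract}
\maketitle

\section{Introduction and Results}

Let $\Lau_n=\C[x_1^{\pm1},\ldots,x_n^{\pm1}]$ and let
\begin{equation}\label{f}
f=\sum_{a\in A}c_ax^a,\qquad c_a\in\C^*,
\end{equation}
be a non-zero element of $\Lau_n$. The finite set $A=\supp f\subset\Z^n$ is the \emph{support} of $f$, its cardinality $t$ is the \emph{number of terms}, and its convex hull $P(f)$ is the \emph{Newton polytope}. Following Grenet \cite{Gr}, we call $f$ \emph{multidimensional} if $\dim P(f)\ge2$. An irreducible element of $\Lau_n$ is either a binomial or multidimensional. Factors are always taken up to units and counted with multiplicity. The problem treated here is to bound the number of irreducible factors of $f$ in terms of $t$ alone.

Questions of this kind go back to Ritt's factorization theory of exponential sums \cite{Ri}. Ritt and Gourin \cite{Go} proved that, for $f$ irreducible and multidimensional, the number of irreducible factors of $f(x_1^{m_1},\ldots,x_n^{m_n})$ is bounded independently of the positive integers $m_i$. Their bounds depend on the degree of $f$; see also \cite{Sc}. Amoroso and Sombra \cite{AS} used the toric Bertini theorem of Fuchs, Mantova and Zannier \cite{FMZ} to show that, for a fixed $F$, the number of irreducible factors of $F(x^{a_1},\ldots,x^{a_k},y)$ over $\C(x)$ is bounded independently of the $a_i$. They conjectured a corresponding description of the multidimensional factors under arbitrary monomial substitutions. That conjecture would give a bound independent of all the exponents, but it does not predict how the bound grows with $t$.

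Factors of bounded degree have been studied for algorithmic purposes. Over number fields this was done by Lenstra \cite{Len}, Kaltofen and Koiran \cite{KK}, and Avenda\~no, Krick and Sombra \cite{AKS}. The last paper bounds the number of factors of degree at most $d$ of $f\in\Q[x,y]$ by a polynomial in $d$ and in the bit size of $f$. The dependence on the coefficients was removed, for multidimensional factors, in the gap theorems of Chattopadhyay, Grenet, Koiran, Portier and Strozecki \cite{CGKPS} and of Grenet \cite{Gr}. These rest on Wronskians. The estimates they give grow with $d$, and they are quadratic in $t$ already for linear factors.

Some restrictions are unavoidable. The polynomial $x^N-1$ shows that binomial factors must be left out. The characteristic matters too: over $\mathbb F_p$ the quadrinomial $y^p-x^p-y+x$ is divisible by $y-x-c$ for every $c\in\mathbb F_p$. Finally, no bound can be better than linear. Let $N$ be odd and let $D_N$ be the Dickson polynomial, defined by $D_N(u+v,uv)=u^N+v^N$. Then $D_N(z,xy)-x^N-y^N$ is monic of degree $N$ in $z$ and has the roots $\zeta x+\zeta^{-1}y$ with $\zeta^N=1$. Hence
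\begin{equation}\label{example}
\prod_{\zeta^N=1}(1-\zeta x-\zeta^{-1}y)=\sum_{j=0}^{(N-1)/2}\frac{N}{N-j}\binom{N-j}{j}(-xy)^j-x^N-y^N .
\end{equation}
This classical identity exhibits a polynomial with $t=(N+5)/2$ terms and $2t-5$ distinct multidimensional linear factors.

Let us outline the two arguments of this paper. On the zero set of an irreducible factor $g$, the equation $f=0$ is an $S$-unit equation with $t$ terms. We restrict it to a plane curve, apply the inequality of Brownawell--Masser and Voloch, and estimate the genus by means of the Newton polygon. It turns out that either $g$ accounts for a share of order at least $1/t^2$ of the degree of $f$, or $g$ divides a proper subsum of $f$. This subsum can be chosen independently of $g$ and with at most $t/2$ terms, which allows an induction. The use of the $S$-unit inequality together with a genus estimate in the study of lacunary polynomials follows Zannier \cite{Za}, and splitting $f$ at a gap is the basic device of \cite{KK,AKS,CGKPS,Gr}.

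The constant in the $S$-unit inequality is quadratic in the number of terms, and no estimate of smaller order is known even in genus $0$ (cf.\ \cite{BB}). To get below $t^2$ we use a different argument, which treats all the factors at once. The logarithmic Mahler measure of $f(e^{w_1}x,e^{w_2}y)$ is a convex function of $w\in\R^2$, and each factor of a suitable kind contributes a definite amount of convexity in every direction. On the other hand, this function must stay close to some of the $t$ affine functions $\log|c_a|+a\cdot w$. Comparing the two facts gives a nearly linear bound.

Our main result is the following.

\begin{Th}\label{thm1}
A non-zero $f\in\Lau_n$ with $t$ terms has at most $\frac83t^2$ multidimensional irreducible factors, counted with multiplicity.
\end{Th}

The theorem holds over any field of characteristic zero. Indeed, the coefficients of $f$ and of its irreducible factors generate a field which embeds in $\C$. If one of these factors splits into binomials over $\C$, then the binomials are conjugate, so they have the same direction and the factor is not multidimensional.

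In particular, the number of factors in the theorem of Ritt and Gourin is at most $8t^2/3$. For exponential sums $\sum_jc_je^{\lambda_jz}$ with $c_j,\lambda_j\in\C$, we obtain a bound for the number of irreducible factors in Ritt's factorization. Such a sum is called \emph{simple} if the differences of its frequencies $\lambda_j$ are rational multiples of a single number.

\begin{Cor}\label{cor}
If a non-zero exponential sum with $t$ terms is a product of $N$ exponential sums, none of which is a product of simple ones, then $N\le\frac83t^2$.
\end{Cor}

The second argument gives the following result. Points and segments are regarded as centrally symmetric.

\begin{Th}\label{thm2}
For every $d\ge1$ there is a constant $C(d)$ with the following property. Let $f\in\C[x_1,\ldots,x_n]$ have $t\ge2$ terms. Then $f$ has at most
\[
C(d)\,t\,(\log t)^2
\]
irreducible factors of total degree at most $d$ whose Newton polytope is not centrally symmetric, counted with multiplicity. In particular, $f$ has at most $C(1)\,t(\log t)^2$ linear factors with at least three terms.
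\end{Th}

By \eqref{example}, the exponent of $t$ in Theorem \ref{thm2} is best possible. The constant $C(d)$ does not depend on $n$; it comes from a compactness argument and we have not computed it. We do not know whether the logarithms can be removed, nor whether a nearly linear bound holds in the generality of Theorem \ref{thm1}. The symmetry condition is needed in our proof to exclude factors such as $(1+x)(1+y)+\varepsilon xy$, which are arbitrarily close to products of binomials.

Section \ref{sec2} contains the facts on Newton polytopes and Ronkin functions that we need. In Section \ref{sec3} we quote three theorems from the literature and prove three auxiliary lemmas. Theorem \ref{thm2} is proved in Section \ref{sec4}. Theorem \ref{thm1} and its corollary are proved in Section \ref{sec5}.

\section{Newton polytopes and Ronkin functions}\label{sec2}

For non-zero $g,h\in\Lau_n$ we have Ostrowski's formula $P(gh)=P(g)+P(h)$. In particular, a product of binomials has a centrally symmetric Newton polytope. For a homomorphism $\lambda\colon\Z^n\to\Z$ and a finite non-empty set $B\subset\Z^n$ we put
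\[
\wid_\lambda(B)=\max\lambda(B)-\min\lambda(B),\qquad \wid_\lambda(g)=\wid_\lambda(\supp g).
\]
Then $\wid_\lambda(gh)=\wid_\lambda(g)+\wid_\lambda(h)$. We denote by $\theta_\lambda$ the derivation of $\Lau_n$ given by $\theta_\lambda x^a=\lambda(a)x^a$. It does not enlarge supports.

\begin{Le}\label{euler}
Let $g\in\Lau_n$ be irreducible with $\wid_\lambda(g)>0$. Then $g\nmid\theta_\lambda g$. Moreover, $g^m$ divides $F\in\Lau_n$ if and only if $g$ divides $\theta_\lambda^jF$ for $0\le j<m$.
\end{Le}

\begin{proof}
We have $\theta_\lambda g\ne0$. If $\theta_\lambda g=gq$, then $P(g)+P(q)\subseteq P(g)$, so $q$ is a constant. This forces $\lambda$ to be constant on $\supp g$, contrary to the assumption. It follows that $\theta_\lambda$ lowers any positive multiplicity of $g$ by exactly one, which gives the second statement.
\end{proof}

We also need two elementary properties of central symmetry.

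\begin{Le}\label{symm}
The following hold.
\begin{enumerate}
\item If a lattice polytope $P\subset\R^n$ is not centrally symmetric, then neither is its image under a suitable linear map $\R^n\to\R^2$ with integer coefficients.
\item A convex polygon which can be dissected into finitely many centrally symmetric convex polygons is centrally symmetric.
\end{enumerate}
\end{Le}

\begin{proof}
A polytope $P$ is centrally symmetric if and only if the function $s(\lambda)=\max\lambda(P)+\min\lambda(P)$ is linear in $\lambda$. If the image of $P$ under every integral map $(\lambda,\lambda')$ is centrally symmetric, then $s$ is additive on integral linear forms. Being homogeneous and continuous, it is linear. This proves (1).

For a convex polygon $P$ and a unit vector $\nu$, let $\delta_\nu(P)$ be the length of the face with outer normal $\nu$ minus the length of the face with outer normal $-\nu$. This quantity is additive under dissection, because interior segments cancel. A convex polygon is determined up to translation by the lengths and outer normals of its edges. So $P$ is centrally symmetric exactly when all $\delta_\nu(P)$ vanish, and (2) follows.
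\end{proof}

Let $\T$ be the unit circle, let $\mu$ denote the Haar probability measure on $\T$ or on $\T^2$, and let $m(F)=\int_{\T^2}\log|F|\,d\mu$ be the logarithmic Mahler measure of a non-zero $F\in\Lau_2$.

\begin{Def}
The \emph{Ronkin function} of a non-zero $g\in\Lau_2$ is
\[
\Ron_g(w)=m\bigl(g(e^{w_1}x,e^{w_2}y)\bigr),\qquad w\in\R^2 .
\]
\end{Def}

It is a convex function, and $\Ron_{gh}=\Ron_g+\Ron_h$. We refer to Passare and Rullg\aa rd \cite{PR} for this and for the description of its Hessian in terms of the curve $g=0$. We use that description in the following form. For a unit vector $v\in\R^2$, the second derivative $\partial_v^2$ is taken in the sense of distributions.

\begin{Pro}\label{hess}
Let $U\subset\C$ be a disc of diameter less than $2\pi$ and let $\eta\colon U\to\C$ be holomorphic with $g(e^z,e^{\eta(z)})=0$. For every unit vector $v\in\R^2$, the positive measure $\partial_v^2\Ron_g$ dominates the image of the measure
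\[
\frac1{2\pi}\,|v_2-v_1\eta'(z)|^2\,d\area(z)
\]
under the map $z\mapsto(\re z,\re\eta(z))$.
\end{Pro}

\begin{proof}
Put $G(z_1,z_2)=g(e^{z_1},e^{z_2})$ and use the unitary coordinates $s=v_1z_1+v_2z_2$ and $\zeta=v_2z_1-v_1z_2$. Let $\Delta_s$ be the Laplacian in $s$. On functions of the real parts of $z_1,z_2$ it acts as $\partial_v^2$. Hence $\partial_v^2\Ron_g$ is $(2\pi)^{-2}$ times the image, under the real part map, of the distribution $\Delta_s\log|G|$ on $(\C/2\pi i\Z)^2$.

For almost every fixed $\zeta$, the Laplacian of $\log|G|$ in $s$ is $2\pi$ times the counting measure of the zeros, with multiplicities. Integrating over $\zeta$, we see that $\Delta_s\log|G|$ is a positive measure. On the graph of $\eta$ it is at least $2\pi|d\zeta/dz|^2\,d\area(z)$, and there $d\zeta/dz=v_2-v_1\eta'$.
\end{proof}

\section{Preliminaries and auxiliary results}\label{sec3}

Let $L/\C$ be a function field of one variable of genus $\gen$ and let $S$ be a finite set of places. An \emph{$S$-unit} is an element of $L^*$ with no zeros or poles outside $S$. We write $\deg u$ for the number of poles of $u\in L^*$, counted with multiplicity. The following inequality is from \cite{BM} and \cite{Vo}.

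\begin{Th}[Brownawell--Masser, Voloch]\label{bm}
Let $m\ge3$ and let $u_1,\ldots,u_m$ be $S$-units with $u_1+\cdots+u_m=0$, any $m-1$ of which are linearly independent over $\C$. Then for all $j,k$ we have
\[
\deg(u_j/u_k)\le\binom{m-1}2(2\gen-2+|S|).
\]
\end{Th}

We recall the short argument, since the constant appears in several forms in the literature. Put $\kappa=\binom{m-1}2$ and let $W_j\ne0$ be the Wronskian of the $u_k$ with $k\ne j$, with respect to a non-constant $z\in L$. The $\kappa$-fold differential $\omega_j=W_j\,(dz)^\kappa/\prod_{k\ne j}u_k$ does not depend on $z$. It is regular outside $S$ and has poles of order at most $\kappa$ in $S$. Thus the $\omega_j$ are sections of one line bundle of degree $\kappa(2\gen-2+|S|)$. Since $W_j=\pm W_k$, we have $\omega_j/\omega_k=\pm u_j/u_k$, and the inequality follows.

For the next estimate, which also holds for singular curves, see \cite{Be}.

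\begin{Th}[Baker's Inequality]\label{baker}
If $h\in\Lau_2$ is irreducible and multidimensional, then the genus of the function field of the curve $h=0$ is at most the number of interior lattice points of $P(h)$.
\end{Th}

The last result we quote is Nazarov's form of Tur\'an's lemma \cite[Ch.~1]{Na}.

\begin{Th}[Nazarov]\label{naz}
There is an absolute constant $C_1\ge1$ such that for every $p=\sum_{k=1}^sb_kz^{m_k}$ with distinct integers $m_k$, and every measurable $E\subseteq\T$ of positive measure,
\[
\sum_{k=1}^s|b_k|\le\Bigl(\frac{C_1}{\mu(E)}\Bigr)^{s-1}\sup_E|p| .
\]
\end{Th}

Suppose that $G\in\Lau_2$ has $s$ terms and that the largest modulus of its coefficients is $H$. Then
\begin{equation}\label{small}
\mu\{|G|\le\varepsilon H\}\le C_1\varepsilon^{1/s}\qquad(0<\varepsilon<1).
\end{equation}
For $s=1$ the set is empty. For $s\ge2$, choose an integer $M$ such that $a\mapsto a_1+Ma_2$ is injective on $\supp G$, apply Theorem \ref{naz} to $G(z,\xi z^M)$, and integrate over $\xi\in\T$.

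The first of the following lemmas is used for Theorem \ref{thm1}, and the other two for Theorem \ref{thm2}.

\begin{Le}\label{curve}
Let $h\in\Lau_2$ be irreducible and multidimensional. Let $B\subset\Z^2$ be a set of $m$ points such that the monomials with exponents in $B$ form a minimal linearly dependent set modulo $h$. Then $m\ge3$, and for every homomorphism $\lambda\colon\Z^2\to\Z$ we have
\[
\wid_\lambda(B)\le(m-1)(m-2)\wid_\lambda(h).
\]
\end{Le}

\begin{proof}
Let $P=P(h)$, let $L=\C(x,y)$ be the function field of the curve $h=0$, and let $S$ be the set of zeros and poles of $x$ and $y$.

For $0\ne a\in\Z^2$ we claim that
\begin{equation}\label{degree}
\deg(x^{a_1}y^{a_2})=\max_{p,p'\in P}\det(a,p-p').
\end{equation}
By homogeneity and a unimodular change of variables we may take $a=(1,0)$. Then both sides equal $[L:\C(x)]$. In particular, no non-trivial monomial is constant in $L$, so $m\ge3$.

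Next we bound $|S|$. Let $\nu\in S$. The minimal valuation among the terms of $h$ is attained at least twice, so $(\nu(x),\nu(y))$ is an inner normal of an edge of $P$. Fix an edge, of lattice length $\ell$. After a unimodular change of variables and multiplication by a monomial, we may assume that $h$ is a polynomial and that the edge lies on the horizontal axis. The places belonging to this edge are then branches of $h=0$ at points $(x_0,0)$ with $x_0\ne0$. Their number is at most the number of non-zero roots of $h(x,0)$, counted with multiplicity, which is $\ell$. Hence $|S|$ is at most the number of lattice points on the boundary of $P$. By Theorem \ref{baker} and Pick's formula,
\begin{equation}\label{chi}
2\gen-2+|S|\le2\area(P).
\end{equation}

Now let $a$ be the difference of two distinct points of $B$. Let $\beta$ be the Euclidean breadth of $P$ perpendicular to $a$, and let $\gamma$ be the length of a longest chord of $P$ parallel to $a$. The right side of \eqref{degree} is $|a|\beta$, and $\area(P)\le\beta\gamma$. Theorem \ref{bm} and \eqref{chi} give
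\[
|a|\beta\le(m-1)(m-2)\beta\gamma .
\]
Thus $a=r(p-p')$ with $p,p'\in P$ and $0<r\le(m-1)(m-2)$. Applying $\lambda$ finishes the proof.
\end{proof}

For a polynomial with $t$ terms, the logarithm of the largest modulus of a coefficient differs from the logarithmic Mahler measure by $O(t)$; see Dobrowolski and Smyth \cite{DS}. We need a version in which $t$ is essentially replaced by the number of coefficients of relevant size.

\begin{Le}\label{mahler}
Let $F=\sum_ab_ax^a\in\Lau_2$ have $t\ge1$ terms and put $K=8\log(6C_1t)$. There is $k\in\{1,\ldots,t\}$ such that at least $k$ of the coefficients satisfy
\[
\bigl|\log|b_a|-m(F)\bigr|\le Kk .
\]
\end{Le}

\begin{proof}
We may assume $m(F)=0$. Let $u_1\le\cdots\le u_t$ be the numbers $\bigl|\log|b_a|\bigr|$, and suppose that $u_k>Kk$ for all $k$. Then for every $T>0$, fewer than $T/K$ of the $u_k$ are at most $T$.

If all $|b_a|\le1$, then $|F|\le\sum_ke^{-Kk}<1$ on $\T^2$, which is impossible. So the largest modulus of a coefficient is $e^E$ with $E>K$.

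For $T\ge E$, let $G_T$ be the sum of those terms of $F$ whose coefficients have modulus at least $e^{-2T}$. It contains the largest term, and its number of terms $s$ satisfies $s\le\min(2T/K,t)$. On $\T^2$ we have
\[
|F-G_T|\le te^{-2T}\le e^{-T}.
\]

At a point where $|F|\le e^{E/2}$ we have $|G_E|\le e^{E/2}+1\le e^{-E/4}e^E$. Hence \eqref{small} gives
\begin{equation}\label{m1}
\mu\{|F|\le e^{E/2}\}\le C_1e^{-K/8}\le\tfrac16 .
\end{equation}
At a point where $|F|\le e^{-T}$ we have $|G_T|\le2e^{-T}\le e^{-T}e^E$. Since $T/s\ge K/4+T/(2t)$, we obtain from \eqref{small} that
\begin{equation}\label{m2}
\int_E^\infty\mu\{|F|\le e^{-T}\}\,dT\le\int_0^\infty C_1e^{-K/4-T/(2t)}\,dT=2tC_1e^{-K/4}<1 .
\end{equation}
Almost everywhere on $\T^2$,
\[
\log|F|\ge\frac E2-\frac{3E}2\,\mathbf 1_{\{|F|\le e^{E/2}\}}-\max(0,-\log|F|-E).
\]
Integrating and using \eqref{m1} and \eqref{m2}, we find $m(F)\ge E/4-1>0$, a contradiction.
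\end{proof}

\begin{Le}\label{convex}
Let $u\colon\R^2\to\R$ be convex, and let $\rho\ge0$ be a bounded measurable function with compact support such that $\partial_v^2u\ge\rho$ for every unit vector $v$. Then for all $T>0$,
\[
\int_{\{|u|\le T\}}\rho(w)\,dw\le4\pi T .
\]
\end{Le}

\begin{proof}
Let $\phi_\varepsilon\ge0$ be a standard mollifier and put $u_\varepsilon=u*\phi_\varepsilon+\varepsilon|w|^2$. This function is smooth, has a positive definite Hessian, and tends to infinity with $|w|$. Its level sets above the minimum are smooth closed convex curves. Their curvature is $\partial_\tau^2u_\varepsilon/|\nabla u_\varepsilon|$, where $\partial_\tau^2u_\varepsilon$ denotes the Hessian evaluated on the unit tangent $\tau$. Each of them has total curvature $2\pi$. As $\partial_\tau^2u_\varepsilon\ge\rho*\phi_\varepsilon$, the coarea formula gives
\[
\int_{\{|u_\varepsilon|\le T'\}}\rho*\phi_\varepsilon\,dw\le\int_{-T'}^{T'}\Bigl(\int_{\{u_\varepsilon=r\}}\frac{\partial_\tau^2u_\varepsilon}{|\nabla u_\varepsilon|}\,d\ell\Bigr)dr\le4\pi T'.
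\]
Let $T'>T$. For small $\varepsilon$, the set $\{|u|\le T\}\cap\supp\rho$ lies in $\{|u_\varepsilon|\le T'\}$. Since $\rho*\phi_\varepsilon\to\rho$ in $L^1$, the lemma follows on letting $\varepsilon\to0$ and then $T'\to T$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec4}

We first show that an asymmetric factor contributes an amount of convexity which is bounded below independently of its coefficients.

\begin{Le}\label{uniform}
Let $B\subset\Z^2$ be a finite set whose convex hull is not centrally symmetric. There is $c>0$ such that, for every $g\in\Lau_2$ with support $B$, there is a disc $D\subset\R^2$ of radius $c$ with
\[
\partial_v^2\Ron_g\ge c\,\mathbf 1_D\quad\text{for all unit vectors }v .
\]
\end{Le}

\begin{proof}
Suppose not, and let $g_k$ be a polynomial with support $B$ for which the conclusion fails with $c=1/k$. We may pass to subsequences. We may also multiply $g_k$, $x$ and $y$ by positive constants, since this only translates the graph of $\Ron_{g_k}$.

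We begin by finding a limit of the $g_k$ which has a multidimensional irreducible factor. Let $h_k\in\R^B$ be the vector of the logarithms of the moduli of the coefficients of $g_k$. For an affinely independent triple $\tau\subseteq B$ and $a\in B$, define a linear form on $\R^B$ by
\[
L_{\tau,a}(h)=h(a)-h_\tau(a),
\]
where $h_\tau$ is the affine function which agrees with $h$ on $\tau$. We may assume that every $L_{\tau,a}(h_k)$ has a limit in $[-\infty,\infty]$. Let $V$ be the common kernel of the forms for which this limit is finite. The distance from $h_k$ to $V$ is bounded. Let $h\in V$ be the point nearest to $h_k$ for one sufficiently large $k$. Then $L_{\tau,a}(h)$ is positive, zero or negative according as the corresponding limit is $+\infty$, finite or $-\infty$.

The upper facets of the convex hull of the points $(a,h(a))$ project to a dissection of the convex hull of $B$. By Lemma \ref{symm}, some piece $Q$ is not centrally symmetric. Let $\tau$ consist of three vertices of $Q$. Then $L_{\tau,a}(h)\le0$ for all $a$, and $Q$ is the convex hull of those $a$ for which equality holds. Rescale $g_k$ so that its coefficients at $\tau$ have modulus $1$. Its coefficient at $a$ then has modulus $\exp L_{\tau,a}(h_k)$. So a subsequence converges to some $g_\infty$ with $P(g_\infty)=Q$. As $g_\infty$ is not a product of binomials, it has a multidimensional irreducible factor.

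Put $G_k(z_1,z_2)=g_k(e^{z_1},e^{z_2})$, also for $k=\infty$. Near a general point of the curve defined by that factor, the zero set of $G_\infty$ is the graph of a holomorphic function $z_2=\eta(z_1)$. The derivative $\eta'$ is not constant. Otherwise $dy/y=\eta'\,dx/x$ on the curve; residues show that $\eta'$ is rational, and the curve is defined by a binomial. We may therefore choose small discs $U$ and $U'$ with the following properties: the zero set of $G_\infty$ in $\overline U\times\overline{U'}$ is the graph of $\eta$, we have $\eta(\overline U)\subset U'$, and $\im\eta'\ne0$ on $\overline U$.

By Rouch\'e's theorem, for large $k$ the zero set of $G_k$ in $U\times U'$ is a non-empty branched covering of $U$. The number of branch points is bounded in terms of $B$, so we may assume that they converge in $\overline U$. Replace $U$ by a smaller disc whose closure avoids their limits. For large $k$ there is then a holomorphic $\eta_k\colon U\to U'$ with $G_k(z,\eta_k(z))=0$, and $\eta_k\to\eta$. After shrinking $U$ once more, $\eta_k'\to\eta'$ uniformly.

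Thus $|\eta_k'|$ is bounded above and $|\im\eta_k'|$ is bounded away from zero, uniformly for large $k$. It follows that $|v_2-v_1\eta_k'|$ has a positive lower bound valid for all real unit vectors $v$. The maps $z\mapsto(\re z,\re\eta_k(z))$ have Jacobian $-\im\eta_k'$ and converge in $C^1$ to a local diffeomorphism. So their Jacobians are bounded, and their images contain a fixed disc $D$ for large $k$. By Proposition \ref{hess} there is $c'>0$ such that $\partial_v^2\Ron_{g_k}\ge c'\mathbf 1_D$ for all $v$ and all large $k$. This contradicts the choice of the $g_k$.
\end{proof}

The next lemma reduces Theorem \ref{thm2} to the case of two variables.

\begin{Le}\label{reduce}
For every $d$ there are $\delta>0$ and a finite set $\Sigma\subset\Z^2$ with the following property. Let $g_1,\ldots,g_N\in\C[x_1,\ldots,x_n]$ have degree at most $d$ and Newton polytopes which are not centrally symmetric. Then there is a linear map $\sigma\colon\R^n\to\R^2$, sending the standard basis into $\Sigma$, such that $\sigma(P(g_j))$ is not centrally symmetric for at least $\delta N$ indices $j$.
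\end{Le}

\begin{proof}
We identify the variables with the standard basis vectors. Divide the $g_j$ into two classes, according as they involve at most $2d^2$ variables or more. One class has at least $N/2$ members. For each class we choose the values of $\sigma$ on the variables independently and uniformly from a suitable finite set. It suffices to show that each $g$ in the class has an asymmetric image with a probability bounded below in terms of $d$.

In the first class there are only finitely many Newton polytopes, up to renaming the variables. For each of them fix a map as in Lemma \ref{symm}, and let $\Sigma_1$ be the set of all values of these maps on basis vectors. With values chosen from $\Sigma_1$, the probability is at least $|\Sigma_1|^{-2d^2}$.

For the second class we use $\Sigma_2=\{(0,0),(1,0),(0,1)\}$. Given $g$, we build a set $Z$ of variables, starting from the empty set. Delete the variables in $Z$ from the monomials of $g$, and let $e$ be the largest degree of the resulting monomials. Stop if $e=0$, or if three of the resulting monomials of degree $e$ involve pairwise disjoint sets of variables. Otherwise take a maximal family of those of degree $e$ with pairwise disjoint sets of variables, and add their variables to $Z$. This adds at most $2d$ variables and lowers $e$.

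The process stops with $|Z|\le2d^2$. Since $g$ involves more than $2d^2$ variables, it stops with $e\ge1$ and with three monomials as described. Suppose that $\sigma$ maps $Z$ to $(0,0)$, and maps the variables of these three monomials to $(0,0)$, $(1,0)$ and $(0,1)$, respectively. Then $\sigma(P(g))$ is the triangle with vertices $(0,0)$, $(e,0)$, $(0,e)$. This happens with probability at least $3^{-2d^2-3d}$. We take $\Sigma=\Sigma_1\cup\Sigma_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $g_1,\ldots,g_N$ be the factors in question, repeated according to multiplicity, and let $\sigma$ be as in Lemma \ref{reduce}. For $\gamma\in(\C^*)^n$, consider the ring homomorphism $\Lau_n\to\Lau_2$ which sends $x^a$ to $\gamma^a$ times the monomial with exponent $\sigma(a)$. For general $\gamma$, the images of $f$ and of the $g_j$ have supports $\sigma(\supp f)$ and $\sigma(\supp g_j)$. The latter sets belong to a finite family depending only on $d$.

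It therefore suffices to prove the following. Let $f\in\Lau_2$ be as in \eqref{f}, with $t$ terms, and let $g_1\cdots g_N$ divide $f$, where each $g_j$ satisfies the conclusion of Lemma \ref{uniform} with the same $c$ and with a disc $D_j$. Then $N=O(t\log^2t)$, with a constant depending only on $c$.

Put $\rho=c\sum_j\mathbf 1_{D_j}$, so that $\int\rho\,dw=\pi c^3N$. For $a\in A$ let
\[
u_a(w)=\Ron_f(w)-\log|c_a|-a\cdot w .
\]
Ronkin functions are convex and additive. Hence $u_a$ is convex and $\partial_v^2u_a\ge\rho$ for every unit vector $v$.

Let $K=8\log(6C_1t)$ and $I=\lceil\log_2t\rceil$. For $w\in\R^2$ we apply Lemma \ref{mahler} to $f(e^{w_1}x,e^{w_2}y)$. It gives some $k\le t$ such that $|u_a(w)|\le Kk$ for at least $k$ elements $a\in A$. Choosing $i$ with $2^{i-1}<k\le2^i$, we see that
\[
1\le\sum_{i=0}^I2^{1-i}\sum_{a\in A}\mathbf 1_{\{|u_a|\le2^iK\}}(w)\qquad\text{for all }w\in\R^2 .
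\]
We multiply by $\rho(w)$, integrate, and apply Lemma \ref{convex} to each $u_a$. This yields
\[
\pi c^3N\le\sum_{i=0}^I2^{1-i}\cdot t\cdot4\pi\,2^iK=8\pi(I+1)Kt .
\]
Thus $N\le8c^{-3}(I+1)Kt$, as required. For the last assertion of the theorem, note that the Newton polytope of a linear polynomial with at least three terms is a simplex of dimension at least two.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec5}

We start with a gap lemma in any number of variables. What matters for our purpose is that its bound is linear in the width of the factor.

\begin{Le}\label{gap}
Let $g\in\Lau_n$ be irreducible and multidimensional, and let $\lambda\colon\Z^n\to\Z$ be a homomorphism with $\wid_\lambda(g)>0$. Let $F_1,F_2\in\Lau_n$ have supports contained in disjoint finite sets $A_1,A_2$. If $g$ divides $F_1+F_2$ but not $F_1$, then there is a set $B\subseteq A_1\cup A_2$ of $m\ge3$ points which meets both $A_1$ and $A_2$ and satisfies
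\[
\wid_\lambda(B)\le(m-1)(m-2)\wid_\lambda(g).
\]
\end{Le}

\begin{proof}
Choose a homomorphism $\lambda'\colon\Z^n\to\Z$ such that $\sigma=(\lambda,\lambda')$ is injective on $A_1\cup A_2\cup\supp g$ and $Q=\sigma(P(g))$ is two-dimensional. This is possible because $\dim P(g)\ge2$ and $\wid_\lambda(g)>0$.

Let $(p,q)$ run over the finitely many primitive vectors parallel to an edge of $Q$. The form $q\lambda-p\lambda'$ is not constant on $\supp g$, so $g\nmid\theta_{q\lambda-p\lambda'}\,g$ by Lemma \ref{euler}. Since $g$ is irreducible, there is $\gamma\in(\C^*)^n$ with
\[
g(\gamma)=0,\qquad F_1(\gamma)\ne0,\qquad(\theta_{q\lambda-p\lambda'}\,g)(\gamma)\ne0\ \text{ for all these }(p,q).
\]
Let $F\mapsto\widetilde F$ be the ring homomorphism $\Lau_n\to\Lau_2$ given by $x^a\mapsto\gamma^aX^{\lambda(a)}Y^{\lambda'(a)}$. Then $P(\widetilde g)=Q$ and $\widetilde g(1,1)=0$. Let $h$ be an irreducible factor of $\widetilde g$ which vanishes at $(1,1)$.

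We claim that $h$ is multidimensional. Otherwise $h=X^pY^q-1$ up to a unit, where $(p,q)$ is primitive and, by Ostrowski's formula, parallel to an edge of $Q$. Then $\widetilde g(z^q,z^{-p})$ vanishes identically. Differentiating at $z=1$ gives $(\theta_{q\lambda-p\lambda'}\,g)(\gamma)=0$, contrary to the choice of $\gamma$.

Modulo $h$ we have $\widetilde F_1+\widetilde F_2=0$, while $\widetilde F_1\ne0$ because $\widetilde F_1(1,1)\ne0$. Consider the linear relations modulo $h$ among the monomials with exponents in $\sigma(A_1\cup A_2)$ in which the part supported on $\sigma(A_1)$ is non-zero modulo $h$. Take one whose support $\sigma(B)$ is minimal, where $B\subseteq A_1\cup A_2$. Then $B$ meets both $A_1$ and $A_2$.

There is no non-trivial relation supported on a proper subset of $\sigma(B)$. Indeed, by minimality its part on $\sigma(A_1)$ would vanish modulo $h$, and subtracting a suitable multiple of it would shrink the support of the chosen relation. So Lemma \ref{curve} applies to $\sigma(B)$, with the first coordinate as linear form. Since $h$ divides $\widetilde g$, its width in this coordinate is at most $\wid_\lambda(g)$. This proves the lemma.
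\end{proof}

Cutting $f$ at its largest gap would lose a factor $t$. We avoid this with the usual covering argument behind the one-dimensional maximal inequality.

\begin{Le}\label{cut}
Let $t\ge2$, let $e_1<\cdots<e_t$ be real numbers, and put $D=e_t-e_1$. There is $i\in\{1,\ldots,t-1\}$ such that
\[
e_q-e_p\ge\frac{(q-p)D}{2(t-1)}\qquad\text{whenever }p\le i<q .
\]
\end{Le}

\begin{proof}
Otherwise $[1,t]$ is covered by intervals $[p,q]$ with integer endpoints for which the inequality fails. In a minimal subcover, each $[i,i+1]$ lies in at least one and at most two intervals. Summing over this subcover, we get
\[
D\le\sum(e_q-e_p)<\frac{D}{2(t-1)}\sum(q-p)\le D,
\]
which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We use induction on $t$. If $t\le2$, then $\dim P(f)\le1$ and $f$ has no multidimensional factor. Let $t\ge3$. Choose $\lambda\colon\Z^n\to\Z$ which is injective on $A$ and non-constant on the support of every irreducible factor of $f$. Let $e_1<\cdots<e_t$ be its values on $A$, so that $D=e_t-e_1=\wid_\lambda(f)$. Take $i$ as in Lemma \ref{cut} and put
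\[
A_1=\{a\in A:\lambda(a)\le e_i\},\qquad A_2=A\setminus A_1 .
\]
Write $f=f_1+f_2$ accordingly. Both $f_1$ and $f_2$ are non-zero.

Call a multidimensional irreducible factor $g$ of $f$ \emph{large} if
\[
\wid_\lambda(g)\ge\frac{D}{2(t-1)(t-2)},
\]
and \emph{small} otherwise. Since widths are additive, $f$ has at most $2(t-1)(t-2)$ large factors, counted with multiplicity.

Let $g$ be a small factor, of multiplicity $r$. We show that $g^r$ divides both $f_1$ and $f_2$. Let $0\le j<r$. By Lemma \ref{euler}, $g$ divides $\theta_\lambda^jf_1+\theta_\lambda^jf_2$. Suppose that it does not divide $\theta_\lambda^jf_1$, and let $B$ be the set of $m$ points given by Lemma \ref{gap}. Let $e_p$ and $e_q$ be the extreme values of $\lambda$ on $B$. Then $p\le i<q$ and $q-p\ge m-1$. Therefore
\[
\frac{(m-1)D}{2(t-1)}\le e_q-e_p\le(m-1)(m-2)\wid_\lambda(g).
\]
As $m\le t$, this makes $g$ large, a contradiction. Hence $g$ divides $\theta_\lambda^jf_1$ for all $j<r$. By Lemma \ref{euler}, $g^r$ divides $f_1$, and so it also divides $f_2$.

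The product of all small factors, with their multiplicities, thus divides both $f_1$ and $f_2$. One of these two polynomials has at most $t/2$ terms. By the induction hypothesis, the number of multidimensional irreducible factors of $f$ is at most
\[
2(t-1)(t-2)+\frac83\Bigl(\frac t2\Bigr)^2\le\frac83t^2. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The frequencies of the $N$ factors generate a subgroup of $\C$ isomorphic to some $\Z^n$. Since distinct exponentials are linearly independent, the exponential sums with frequencies in this group form a ring isomorphic to $\Lau_n$. Monomials and binomials correspond to simple sums. So each of the $N$ factors has a multidimensional irreducible divisor, and Theorem \ref{thm1} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} F. Amoroso and M. Sombra, \emph{Factorization of bivariate sparse polynomials}, Acta Arith. \textbf{191} (2019), 361--381.

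\bibitem{AKS} M. Avenda\~no, T. Krick and M. Sombra, \emph{Factoring bivariate sparse (lacunary) polynomials}, J. Complexity \textbf{23} (2007), 193--216.

\bibitem{Be} P. Beelen, \emph{A generalization of Baker's theorem}, Finite Fields Appl. \textbf{15} (2009), 558--568.

\bibitem{BB} J. Browkin and J. Brzezi\'nski, \emph{Some remarks on the $abc$-conjecture}, Math. Comp. \textbf{62} (1994), 931--939.

\bibitem{BM} W. D. Brownawell and D. W. Masser, \emph{Vanishing sums in function fields}, Math. Proc. Cambridge Philos. Soc. \textbf{100} (1986), 427--434.

\bibitem{CGKPS} A. Chattopadhyay, B. Grenet, P. Koiran, N. Portier and Y. Strozecki, \emph{Factoring bivariate lacunary polynomials without heights}, Proc. ISSAC 2013; arXiv:1206.4224.

\bibitem{DS} E. Dobrowolski and C. Smyth, \emph{Mahler measures of polynomials that are sums of a bounded number of monomials}, Int. J. Number Theory \textbf{13} (2017), 1603--1610.

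\bibitem{FMZ} C. Fuchs, V. Mantova and U. Zannier, \emph{On fewnomials, integral points, and a toric version of Bertini's theorem}, J. Amer. Math. Soc. \textbf{31} (2018), 107--134.

\bibitem{Go} E. Gourin, \emph{On irreducible polynomials in several variables which become reducible when the variables are replaced by powers of themselves}, Trans. Amer. Math. Soc. \textbf{32} (1930), 485--501.

\bibitem{Gr} B. Grenet, \emph{Bounded-degree factors of lacunary multivariate polynomials}, J. Symbolic Comput. \textbf{75} (2016), 171--192.

\bibitem{KK} E. Kaltofen and P. Koiran, \emph{Finding small degree factors of multivariate supersparse (lacunary) polynomials over algebraic number fields}, Proc. ISSAC 2006, 162--168.

\bibitem{Len} H. W. Lenstra, Jr., \emph{On the factorization of lacunary polynomials}, Number Theory in Progress, Vol.~1, de Gruyter, Berlin, 1999, 277--291.

\bibitem{Na} F. L. Nazarov, \emph{Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type}, St. Petersburg Math. J. \textbf{5} (1994), 663--717.

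\bibitem{PR} M. Passare and H. Rullg\aa rd, \emph{Amoebas, Monge--Amp\`ere measures, and triangulations of the Newton polytope}, Duke Math. J. \textbf{121} (2004), 481--507.

\bibitem{Ri} J. F. Ritt, \emph{A factorization theory for functions $\sum_{i=1}^na_ie^{\alpha_ix}$}, Trans. Amer. Math. Soc. \textbf{29} (1927), 584--596.

\bibitem{Sc} A. Schinzel, \emph{Polynomials with Special Regard to Reducibility}, Cambridge University Press, 2000.

\bibitem{Vo} J. F. Voloch, \emph{Diagonal equations over function fields}, Bol. Soc. Brasil. Mat. \textbf{16} (1985), 29--39.

\bibitem{Za} U. Zannier, \emph{On the number of terms of a composite polynomial}, Acta Arith. \textbf{127} (2007), 157--167.

\end{thebibliography}

\end{document}
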